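# Modular graph functions and single-valued multiple zeta values in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Zerbini and of D'Hoker, Green, Gürdoğan and Vanhove that the cusp expansion of every modular graph function has single-valued multiple zeta values as coefficients. We prove the same statement in every genus, at every maximal degeneration. We also prove Brown's conjecture that genus-one modular graph functions are equivariant iterated Eisenstein integrals. The method extends the point-by-point integration that Banks, Panzer and Pym developed for Kontsevich's integrals.

## 1. Introduction

Let $R=\mathcal Z^{\rm sv}\subset\mathbb R$ be the $\mathbb Q$-algebra of single-valued multiple zeta values [Br2]. Its definition is recalled in §4. It contains the odd zeta values and conjecturally does not contain $\zeta(2)$.

For $\tau$ in the upper half-plane put $q=e^{2\pi i\tau}$, $y=\pi\operatorname{Im}\tau$ and $\mathbb L=\log|q|$. The Green function of $E=\mathbb C/(\mathbb Z+\tau\mathbb Z)$ is
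$$G(z)=-\log\left|\frac{\theta_1(z,\tau)}{\eta(\tau)}\right|^2+\frac{2\pi(\operatorname{Im}z)^2}{\operatorname{Im}\tau}.$$
Let $\Gamma$ be a graph with vertices $0,\dots,n$ and $|\Gamma|$ edges. Multiple edges are allowed, but self-loops are not. Its *modular graph function* is
$$D_\Gamma(\tau)=\int_{E^n}\prod_{\text{edges }ij}G(z_i-z_j)\prod_{i=1}^n\frac{d^2z_i}{\operatorname{Im}\tau},\qquad z_0=0.$$
These $SL_2(\mathbb Z)$-invariant functions make up the low-energy expansion of genus-one closed string integrands.

### Previous work

Zerbini [Ze] and D'Hoker–Green–Gürdoğan–Vanhove [DGGV] conjectured in 2015 that the expansion of $D_\Gamma$ in $q,\bar q,y^{\pm1}$ has coefficients in $R$. Brown [Br3] constructed an algebra $\mathcal{MI}^E$ of equivariant iterated Eisenstein integrals and conjectured that $D_\Gamma\in\mathcal{MI}^E[\mathbb L^{\pm1}]$. The best previous results known to me are these.

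* Zerbini [Ze] showed that the coefficients are cyclotomic multiple zeta values.
* Panzer [Pa] announced in lectures an expression of $D_\Gamma$ through elliptic multiple zeta values and their conjugates, hence through iterated Eisenstein integrals. This gives ordinary multiple zeta values as coefficients, but not single-valued ones [DKS, footnote 3].
* For graphs with two vertices, the coefficient of $q^0\bar q^0$ involves only odd zeta values, by D'Hoker–Green [DG] and Zagier–Zerbini [ZZ]. Vanhove–Zerbini [VZ] treated this case by single-valued integration.
* Further families and much evidence for both conjectures appear in [DKS, D1, D2]. Single-valuedness in general is still listed as conjectural in [SST].
* In genus two, D'Hoker–Green–Pioline [DGP] computed the degenerations of graphs with one or two edges and found odd zeta values.

### New results

**Theorem A.** *For every $\Gamma$ and large $y$,*
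$$D_\Gamma=\sum_{a,b\ge0}d_{a,b}(y)\,q^a\bar q^{\,b},\qquad d_{a,b}\in R[y,y^{-1}].$$
*The same holds if any of the factors $G$ are replaced by $(2\pi i)^{-1}\partial_zG$ or its conjugate, provided the integral converges absolutely.*

By subdividing edges, the second statement covers the modular graph forms with edge weights $(2\pi ip)^{-a}(2\pi i\bar p)^{-b}$, where $p$ is the lattice momentum, $a,b\ge0$ and $a+b\ge2$.

**Theorem B.** *For every $\Gamma$ we have $D_\Gamma\in\sum_{r\ge0}\mathbb L^r\,\mathcal{MI}^E_{r,r}$, where the subscripts are the modular weights.*

For higher genus we use the standard coordinates at a maximally degenerate curve [IN]. Take a connected trivalent graph with first Betti number $g\ge1$, possibly with legs. Attach to each vertex a sphere, and match its points $0,1,\infty$ with the three half-edges. For each half-edge $h$ choose a coordinate $u_h$ vanishing at the matching point, among the six *anharmonic coordinates* $z,\,1-z,\,1/z,\dots$. For each edge $e=\{h,h'\}$, glue by $u_hu_{h'}=t_e$. The result is a *plumbing family* of stable curves $C_t$ over a small polydisc $\Delta$, marked by the legs. It is the universal deformation of $C_0$.

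An *$R$-expansion* in variables $t$ is a series
$$\sum_{a,b,l}c_{a,b,l}\;t^a\,\bar t^{\,b}\prod_e(\log|t_e|^2)^{l_e},\qquad c_{a,b,l}\in R,\tag{1}$$
that converges absolutely for small nonzero $t_e$. The integer multi-indices $a,b$ are bounded below, and $l\ge0$ is bounded.

Choose a symplectic homology basis $A_I,B_I$ in which the $A_I$ are the necks of the edges outside a spanning tree. Let $\nu_I$ be the holomorphic differentials with $\oint_{A_J}\nu_I=2\pi i\,\delta_{IJ}$. Put
$$\ell_{IJ}=2\operatorname{Re}\oint_{B_J}\nu_I,\qquad \kappa=\frac1g\sum_{I,J}(\ell^{-1})_{IJ}\frac{\nu_I\wedge\bar\nu_J}{2\pi i}.$$
Thus $\ell$ is $-4\pi$ times the imaginary part of the period matrix, and $\kappa$ is the Arakelov measure. Let $\mathcal G(x,x')\sim-\log|x-x'|^2$ be the Arakelov Green function. For a graph $\Gamma$ with vertices $1,\dots,n$, the *modular graph tensor* is
$$D_\Gamma^{\mathbf I,\mathbf J}=\int_{C_t^n}\prod_{\text{edges }ij}\mathcal G(x_i,x_j)\prod_{i=1}^n\frac{\nu_{I_i}\wedge\bar\nu_{J_i}}{2\pi i}(x_i).$$
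Contracting the indices with $\ell^{-1}$ gives higher-genus modular graph functions, including the Kawazumi–Zhang invariant [DGP].

**Theorem C.** *In every plumbing family, $(\det\ell)^{3|\Gamma|}D_\Gamma^{\mathbf I,\mathbf J}$ has an $R$-expansion with $a,b\ge0$. The entries of $\ell$ have such expansions with rational coefficients.*

No transcendence conjecture is used. We do not study the weights of the zeta values that occur.

### Method

The idea taken from Banks–Panzer–Pym [BPP] is to find a class of single-valued forms, built from functions with unipotent monodromy, that is stable under integrating out one marked point. Each integration uses a regularised Stokes theorem and the single-valued primitives introduced by Schnetz [Sc].

The new step is to separate the analysis from the arithmetic. Our class is defined only by monodromy and growth, so it exists in every genus (§3). On each component of a maximally degenerate curve, the expansion coefficients of its members are forced to be single-valued polylogarithms in one variable. This carries the property of having an $R$-expansion from one marked point to the whole curve (§§4–5). Theorems A and C follow in §6, and Theorem B in §7.

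## 2. The class of forms

Fix a plumbing family with at least one leg. Let $\bar X_n$ be the moduli space of its curves with $n$ further marked points $x_1,\dots,x_n$, so that $\bar X_0=\Delta$. Let $X_n$ be the locus of smooth curves.

We use the following standard facts [Kn]. The space $\bar X_n$ is a connected manifold, and $\bar X_n\setminus X_n$ is a normal crossings divisor. The forgetful map $\pi:\bar X_{n+1}\to\bar X_n$ is the universal curve. Near a smooth point of a fibre it is a projection $(u,s)\mapsto s$. Near a node it is $(u,v,s)\mapsto(uv,s)$.

If $p_j$ are the marked points, the local system $H_1(C,\{p_j\})$ on $X_n$ is unipotent. Indeed, the monodromy acts on $H_1(C)$ through Dehn twists in disjoint necks, and it acts trivially on the quotient.

Let $\omega$ be the relative dualising sheaf of $\pi$, twisted by the marked points. It has the frame $du/u$ at nodes and marked points. Let $\mathcal K_n$ be the line bundle of logarithmic $n$-forms on $\bar X_n$ relative to $\Delta$. Then $\mathcal K_{n+1}=\omega\otimes\pi^*\mathcal K_n$. Call a boundary component *horizontal* if it dominates $\Delta$.

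**Definition.** Let $\mathcal K$ be a line bundle on $\bar X_n$. A multivalued holomorphic section of $\mathcal K$ on $X_n$ is *admissible* if it satisfies two conditions.

* **(U)** Its branches span a finite-dimensional unipotent representation of $\pi_1(X_n)$.
* **(L)** Near each boundary point, where the boundary is $s_1\cdots s_k=0$, each branch is a polynomial in the $\log s_i$. The coefficients are meromorphic, with poles only on horizontal boundary components.

Let $\mathcal N(X_n,\mathcal K)$ consist of the single-valued finite sums $\sum\alpha_i\otimes\bar\beta_i$ with $\alpha_i,\beta_i$ admissible.

Sums and products of admissible sections are admissible. We regard elements of $\mathcal N(X_n,\mathcal K_n)$ as relative $(n,n)$-forms. We will use two elementary facts.

**Polarisation.** An identity $\sum f_i(x)\overline{g_i(x)}=0$ between holomorphic germs persists when $x$ and $\bar x$ are made independent. Hence, in a shortest expression $\sum f_i\bar g_i$ of a germ, the spans $V=\langle f_i\rangle$ and $V'=\langle g_i\rangle$ are uniquely determined. They are contained in the corresponding spans of any other expression. If a single-valued section has such an expression near every point, then $V,V'$ are local systems, and $\sum f_i\otimes\bar g_i$ is a global flat section of $V\otimes\overline{V'}$.

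Polarisation also shows that expansions in $s,\bar s,\log s,\log\bar s$ are unique. For a single-valued section, the logarithms can therefore occur only through $\log|s_i|^2$.

**Descent.** Suppose that a finite $\mathbb C$-linear combination of series with rational coefficients has all its coefficients in $R$. Then it is an $R$-linear combination of the same series. To see this, apply a $\mathbb Q$-linear projection $\mathbb C\to R$.

**The corners $c_n$.** Fix a leg $p$ with coordinate $u$, and define $s_i$ by $u(x_i)=s_1\cdots s_i$. Then $(t,s_1,\dots,s_n)$ are coordinates at a point $c_n\in\bar X_n$. Near $c_n$, the universal curve is again a plumbing family with exactly these parameters. Its $n$ new spheres have coordinates $u/u(x_i)$. The point $c_{n+1}$ is the marked point $p$ on the fibre over $c_n$. At $c_n$ we use the frame $\bigwedge_i ds_i/s_i$ of $\mathcal K_n$.

**Theorem 2.1.** *Let $\Omega\in\mathcal N(X_n,\mathcal K_n)$ be absolutely integrable on the fibres of $X_n\to X_0$, and suppose it has an $R$-expansion at $c_n$. Then $(2\pi i)^{-n}\int\Omega$ has an $R$-expansion at $t=0$ with $a,b\ge0$.*

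The proof occupies §§3–5.

## 3. Integration preserves the class

Write $\pi:\bar Y\to\bar X$ for $\bar X_{n+1}\to\bar X_n$, and $F=C\setminus\{p_j\}$ for a fibre of $Y\to X$. Let $V$ be the local system spanned by the branches of finitely many admissible sections of $\omega\otimes\pi^*\mathcal K$.

A *coordinate system* over an open set $U\subset\bar X$ is a choice of holomorphic fibre coordinates $u_j$ centred at the $p_j$. Near $p_j$, a branch $\alpha\in V$ has an expansion
$$\alpha=\sum_{k\ge-k_0}\sum_l a_{k,l}\,u_j^k(\log u_j)^l\,\frac{du_j}{u_j},$$
where $k_0\ge0$ is any fixed bound for the pole orders. A primitive of $\alpha$ has a similar expansion. The *regularised integral* of $\alpha$ along a path from $p_i$ to $p_j$ is the difference of the coefficients of $u^0(\log u)^0$ in a primitive at the two ends.

Let $\operatorname{Per}(V)$ be the sheaf on $U\cap X$ spanned over $\mathbb C$ by all regularised integrals and all $a_{k,l}$ with $|k|\le k_0$. All paths and all branches are allowed.

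**Lemma 3.1.** *Let $M$ be a local system of holomorphic sections of $\mathcal K$ on $X$. If $M\subset\operatorname{Per}(V)$ for every coordinate system, then the sections of $M$ are admissible.*

*Proof of (U).* Since $g\ge1$, there is a relative holomorphic differential $\nu$ over $\Delta$ that is nonzero at all marked points of one given fibre of $\pi$. The functions $u_j=\int_{p_j}\nu$ form a coordinate system over the complement $U$ of a proper analytic subset of $X$. The map $\pi_1(U)\to\pi_1(X)$ is onto. So it suffices to show that $\operatorname{Per}(V)$ is unipotent of finite rank on $U$.

Choose a flag $0=V_0\subset\dots\subset V_r=V$ with trivial rank-one quotients, and let $\alpha$ generate $V_i/V_{i-1}$. Work modulo $\operatorname{Per}(V_{i-1})$. Then the choice of branch of $\alpha$ does not matter. Changing the branch of $\log u_j$ changes $a_{k,l}$ by a combination of the $a_{k,l'}$ with $l'>l$. So the finitely many $a_{k,l}$ span a unipotent local system.

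Modulo these as well, the regularised integral of $\alpha$ is additive under concatenation. It is also unchanged by winding around a puncture or changing a logarithm. It therefore factors through a flat map from the unipotent local system $H_1(C,\{p_j\})$. Induction on $i$ proves (U).

*Proof of (L).* Choose a coordinate system near a boundary point $b\in\bar X$. The $a_{k,l}$ satisfy (L) because $\alpha$ does.

Cover the compact fibre over $b$ by finitely many of the charts of §2. In each chart, termwise integration gives every branch of $\alpha$ a fibrewise primitive of the form (L). At a node $uv=s$, first substitute $\log v=\log s-\log u$. Then $u^av^c(\log u)^l\,du/u$ has a primitive $u^av^cQ(\log u)$, where $\deg Q\le l+1$. The coefficients of $Q$ are bounded independently of $a,c$, so convergence is preserved.

A path in a nearby fibre is homotopic to a concatenation of paths, each inside one chart. We can take the intermediate endpoints on holomorphic sections through smooth unmarked points of the fibre over $b$. A regularised integral is thus a finite signed sum of restrictions of local primitives to such sections and of their constant terms at marked points. Each term satisfies (L). No new poles appear, since the divisors $u=0$ and $v=0$ at a node are horizontal exactly when $s=0$ is. ∎

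**Proposition 3.2.** *Let $\Omega\in\mathcal N(Y,\mathcal K_{n+1})$, with local systems $V,V'$, be absolutely integrable on a dense set of fibres. There is $\pi_*\Omega\in\mathcal N(X,\mathcal K_n)$ that equals $\int_F\Omega$ whenever this integral converges absolutely.*

*In any coordinate system, $\pi_*\Omega$ lies in $\operatorname{Per}(V)\cdot\overline{\operatorname{Per}(V')}$. It is the coefficient of $\epsilon^0(\log\epsilon)^0$ in $\int_{F_\epsilon}\Omega$, where $F_\epsilon$ is the complement of the discs $|u_j|<\epsilon$.*

*Proof.* Use the same $k_0$ for $V$ and $V'$, and work over a small ball in $X$. Cut $F$ into simply connected polygons $T$ along disjoint arcs between punctures. Take the arcs radial near their ends, with angles independent of the base point.

On $T$ write $\Omega=\sum_i\alpha_i\wedge\bar\beta_i$ with $\alpha_i\in V$ and $\beta_i\in V'$. For $\alpha\in V$, let $\Phi_T(\alpha)$ be the primitive whose constant term vanishes at one chosen corner of $T$. Then
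$$\psi_T=\sum_i\Phi_T(\alpha_i)\,\bar\beta_i$$
is a primitive of $\Omega$ on $T$. It depends only on the global flat tensor $\sum\alpha_i\otimes\bar\beta_i$.

Along an arc $\gamma$ with sides $T,T'$ we may therefore use the same branches on both sides. This gives $\psi_T-\psi_{T'}=\sum_ic_{\gamma,i}\bar\beta_i$. The constants $c_{\gamma,i}=\Phi_T(\alpha_i)-\Phi_{T'}(\alpha_i)$ are regularised integrals. Stokes' theorem gives
$$\int_{F_\epsilon}\Omega=\sum_{\gamma,i}c_{\gamma,i}\,\overline{\int_{\gamma\cap F_\epsilon}\beta_i}\;+\sum_{\text{corners}}\int\psi_T ,\tag{2}$$
where the last integrals are over circular arcs of radius $\epsilon$. This is a form of Riemann's bilinear relation; compare [BD].

Each term of (2) has an expansion in $\epsilon^k(\log\epsilon)^l$. The constant term of $\int_{\gamma\cap F_\epsilon}\beta_i$ lies in $\operatorname{Per}(V')$. On a circular arc, only products $u^k\bar u^{k'}$ with $k+k'=0$ contribute to the constant term, and then $|k|,|k'|\le k_0$. The corresponding coefficients of $\Phi_T(\alpha_i)$ and $\beta_i$ lie in $\operatorname{Per}(V)$ and $\operatorname{Per}(V')$. So the constant term of (2) lies in $\operatorname{Per}(V)\cdot\overline{\operatorname{Per}(V')}$.

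This constant term is real analytic, and it equals $\int_F\Omega$ wherever the integral converges absolutely. By density it is independent of all choices, so it defines a global section $\pi_*\Omega$. By polarisation, its two local systems lie in $\operatorname{Per}(V)$ and $\operatorname{Per}(V')$ for every coordinate system. Lemma 3.1 finishes the proof. ∎

## 4. The thrice-punctured sphere

Let $S=\mathbb P^1\setminus\{0,1,\infty\}$ and $O=\mathbb Q[z,z^{-1},(1-z)^{-1}]$. Define the algebra of functions $\mathcal N(S)$ by (U) and (L), allowing poles at all three punctures.

Let $L(z)=\sum_wL_w(z)\,w$, summed over words in $e_0,e_1$, be the solution of
$$L'=\Big(\frac{e_0}z+\frac{e_1}{z-1}\Big)L,\qquad L\sim z^{e_0}\quad(z\to0).$$
The polylogarithms $L_w$ lie in $\mathbb Q[[z]][\log z]$ and are linearly independent over $\mathbb C(z)$.

We use Brown's theorem [Br1, Br2]. There is a series $e_1'=e_1+(\text{longer words})$ such that $\mathcal L(z)=L(z)\tilde L(\bar z)$ is single-valued, where
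$$\tilde L'=\tilde L\Big(\frac{e_0}{\bar z}+\frac{e_1'}{\bar z-1}\Big),\qquad\tilde L\sim\bar z^{e_0}.$$
Moreover, every single-valued linear combination of the products $L_w\overline{L_{w'}}$ is a linear combination of the coefficients $\mathcal L_w$ of $\mathcal L$. By definition, $R$ is generated by the coefficients of the regularised value $W$ of $\mathcal L$ at $1$.

Near $z=1$, the two differential equations give
$$\mathcal L=H(1-z)\,(1-z)^{e_1}\,W\,(1-\bar z)^{e_1'}\,\tilde H(1-\bar z).$$
Here $H$ and $\tilde H$ are power series with constant term $1$, with coefficients in $\mathbb Q\langle\!\langle e_0,e_1\rangle\!\rangle$ and $\mathbb Q\langle\!\langle e_0,e_1'\rangle\!\rangle$ respectively. Single-valuedness forces $e_1'=W^{-1}e_1W$. Hence every $\mathcal L_w$ has an $R$-expansion in $z$ at $0$ and in $1-z$ at $1$.

**Lemma 4.1.** *Suppose $f\in\mathcal N(S)$ has an $R$-expansion in one anharmonic coordinate. Then it has an $R$-expansion in all six. Moreover, $f=\partial_z\Phi$ for some $\Phi\in\mathcal N(S)$ with the same property.*

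*Proof.* Every unipotent representation of $\pi_1(S)$ is the monodromy of an equation $Z'=(N_0/z+N_1/(z-1))Z$ with strictly upper triangular $N_0,N_1$ [De, §12]. Take a basis of the branches of an admissible function, written as a row, and a fundamental solution $Z$ with the same monodromy. The product of the row with $Z^{-1}$ is single-valued and meromorphic on $\mathbb P^1$. So admissible functions lie in $\sum_w\mathbb C\,O\,L_w$. Linear independence and Brown's theorem now give
$$f=\sum_wr_w\mathcal L_w,\qquad r_w\in\mathbb C\otimes O\otimes\bar O .$$

Suppose $f$ has an $R$-expansion in $z$. By descent, $f=\sum r_{w,w'}L_w\overline{L_{w'}}$ with $r_{w,w'}\in R\otimes O\otimes\bar O$. The difference $\mathcal L_w-L_w$ involves only products whose antiholomorphic word is nonempty. Hence $r_w=r_{w,\varnothing}$, and $f$ belongs to
$$\mathcal A=\sum_wR\,O\,\bar O\,\mathcal L_w .$$
Elements of $\mathcal A$ have $R$-expansions in both $z$ and $1-z$. Also, substitution turns an $R$-expansion in $z$ into one in $z/(z-1)$. The involutions $z\mapsto1-z$ and $z\mapsto z/(z-1)$ generate the anharmonic group, which preserves $\mathcal N(S)$. This proves the first claim.

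For the second, write $r\in O$ as $r_1'+a/z+b/(z-1)$ with $r_1\in O$ and $a,b\in\mathbb Q$. Then
$$r\mathcal L_w=\partial_z\big(r_1\mathcal L_w+a\mathcal L_{e_0w}+b\mathcal L_{e_1w}\big)-r_1\,\partial_z\mathcal L_w .$$
Induction on the length of $w$ shows that $\partial_z:\mathcal A\to\mathcal A$ is onto. ∎

## 5. Integration preserves $R$-expansions

**Proposition 5.1.** *In Proposition 3.2, suppose that $\Omega$ has an $R$-expansion at $c_{n+1}$. Then $(2\pi i)^{-1}\pi_*\Omega$ has an $R$-expansion at $c_n$.*

*Proof.* Near $c_n$ the map $\pi$ is a plumbing family. Rename all its parameters $t_e$ and suppress the frame of $\mathcal K_n$. Let $\mu$ run over the monomials $t^a\bar t^{\,b}\prod(\log|t_e|^2)^{l_e}$.

*Step 1: expansion along the spheres.* Consider a component of the central fibre, with its special points removed. It is a copy of $S$. Near any compact subset of it, the family is a product. Expand an admissible form there in powers of $t$ and $\log t$.

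Each coefficient is a multivalued form on $S$. It satisfies (U), because taking a coefficient commutes with continuation in $z$. It also satisfies (L). At a leg this is immediate. At a node $uv=t_e$, substitute
$$v=t_e/u,\qquad\log v=\log t_e-\log u\tag{3}$$
into the expansion at the node. The coefficient of $t_e^b$ comes only from the terms with $v^b$, so its pole at $u=0$ has finite order.

Therefore, on each sphere,
$$\Omega=\sum_\mu\mu\,f_\mu(z)\,dz\wedge d\bar z,\qquad f_\mu\in\mathcal N(S).$$
The $f_\mu$ are single-valued by uniqueness of the expansion.

*Step 2: propagation.* The substitution (3) is invertible and has rational coefficients. It is injective on the monomials $u^av^b$, so it involves no infinite sums. Thus $\Omega$ has an $R$-expansion at a node if and only if all $f_\mu$ have $R$-expansions at one of its two branches, and either branch may be used. The same holds at a leg. The change of frame is harmless, because $du/u\in O^\times dz$.

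By hypothesis, $\Omega$ has an $R$-expansion at the leg $p$. Lemma 4.1 carries this to the other special points of the same sphere, and (3) carries it across nodes. The central fibre is connected. Hence $\Omega$ has an $R$-expansion at every node and leg, and Lemma 4.1 applies to every $f_\mu$.

*Step 3: integration.* Fix a small $\rho>0$ and take $t$ sufficiently small in terms of $\rho$. Cut the fibre along the circles $|u_h|=\rho$ into three-holed spheres, necks, and discs around the legs. We claim that, for each piece, the coefficient of $\mu$ in $(2\pi i)^{-1}\int\Omega$ is a convergent series in
$$R((\rho^2))[\log\rho^2].\tag{4}$$

*Three-holed spheres.* Write $f_\mu=\partial_z\Phi$ as in Lemma 4.1. Stokes' theorem reduces the integral to the integrals of $\Phi\,d\bar z/2\pi i$ over three circles. On each of them,
$$\Phi\,d\bar z=\sum c_{a,b,l}\,u^a\bar u^b(\log|u|^2)^l\,\frac{d\bar u}{\bar u},\qquad c_{a,b,l}\in R.$$
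So the circle contributes $\pm\sum c_{a,a,l}\,\rho^{2a}(\log\rho^2)^l$.

*Necks.* A neck is given by $uv=t_e$ and $|t_e|/\rho\le|u|\le\rho$. Integrate the expansion at the node termwise. The integral of
$$u^a\bar u^{a'}v^b\bar v^{b'}(\log|u|^2)^j(\log|v|^2)^{l}\,\frac{du\wedge d\bar u}{2\pi i\,|u|^2}$$
vanishes unless $a-b=a'-b'$. Call this common value $k$. With $r=|u|^2$, the integral is
$$-t_e^b\bar t_e^{\,b'}\int_{|t_e|^2/\rho^2}^{\rho^2}r^k(\log r)^j(\log|t_e|^2-\log r)^l\,\frac{dr}r
=t_e^b\bar t_e^{\,b'}\rho^{2k}Q_1+t_e^a\bar t_e^{\,a'}\rho^{-2k}Q_2 .$$
Here $Q_1,Q_2\in\mathbb Q[\log\rho^2,\log|t_e|^2]$ have degrees and coefficients bounded independently of $k$. For fixed $\mu$, the exponents of $\rho$ are bounded below, and each receives finitely many contributions. This gives a series in (4).

*Discs.* Integrate over $\epsilon\le|u|\le\rho$ and take the constant term in $\epsilon$, as in Proposition 3.2. The computation is the same, with only the upper limit contributing.

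This proves the claim. The sum over all pieces is the coefficient of $\mu$ in $(2\pi i)^{-1}\pi_*\Omega$, which does not depend on $\rho$. It therefore equals the constant term of a series in (4), and so lies in $R$. ∎

*Proof of Theorem 2.1.* Apply Propositions 3.2 and 5.1 $n$ times. Fubini's theorem gives the integrability needed at each step. There are no negative powers of $t$ or $\bar t$ at the end, because $\bar X_0$ has no horizontal boundary. ∎

## 6. Green functions

### Proof of Theorem A

Take one sphere with coordinate $x$, glue $0$ to $\infty$ with parameter $q$, and put the leg at $x=1$. This is the family $\mathbb C^*/q^{\mathbb Z}$ with $x=e^{2\pi iz}$. We may take $\Delta$ to be the whole unit disc. Put $\ell=\log|q|^2=-4y$ and
$$\theta(x)=(1-x)\prod_{k\ge1}(1-q^kx)(1-q^k/x).$$
The product formula for $\theta_1$ gives
$$G=-\frac\ell{12}+\frac12\log|x|^2-\frac{(\log|x|^2)^2}{2\ell}-\log|\theta(x)|^2,\qquad
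\frac{d^2z}{\operatorname{Im}\tau}=\frac1{2\pi i\,\ell}\,\frac{dx\wedge d\bar x}{|x|^2}.\tag{5}$$

The functions $\log q$, $\log x_i$ and $\log\theta(x_i/x_j)$ are admissible on $X_n$. Property (U) follows from $\theta(qx)=-x^{-1}\theta(x)$. For (L), note that near a boundary point each $x_i$ and each $1-q^kx_i/x_j$ is meromorphic, with no zeros or poles off the boundary. So each is a monomial times a unit. The tail of the infinite product converges to a unit.

The function $x\partial_x\log\theta$, evaluated at $x_i/x_j$, is admissible too. It is locally meromorphic, and its branches differ by integers. It has no pole along $q=0$, whose generic point is a nodal cubic with distinct smooth marked points.

At $c_n$ we have $x_0=1$ and $x_i=1-s_1\cdots s_i$. Hence $1-x_i/x_j$ is, up to sign, a monomial times a rational power series with constant term $1$. By (5), both $\ell G$ and $\ell\,x\partial_xG$ have expansions (1) with rational coefficients.

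It follows that $(2\pi i)^n\ell^{\,n+|\Gamma|}$ times the integrand satisfies the hypotheses of Theorem 2.1. Since $x\partial_x=(2\pi i)^{-1}\partial_z$, this proves both statements. ∎

### Proof of Theorem C

We may assume there is a leg. Otherwise, insert a new vertex with a leg into an edge $e$. This replaces $t_e$ by a product $t't''$ and does not change the integrals. By uniqueness of expansions, an $R$-expansion in $t',t''$ of a function of $t't''$ gives one in $t_e$.

For four distinct points put
$$h=\mathcal G(x,\xi)-\mathcal G(x,\xi')-\mathcal G(x',\xi)+\mathcal G(x',\xi').$$
Since $\mathcal G$ has mean zero for $\kappa$, we have $\mathcal G(x,\xi)=\iint h\,\kappa(x')\kappa(\xi')$. Use this for every edge of $\Gamma$. We obtain an absolutely convergent integral over $N=n+2|\Gamma|$ points.

Let $\nu_*$ be the differential with simple poles of residues $1,-1$ at $\xi,\xi'$ and with zero $A$-periods. Then
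$$h=-2\operatorname{Re}\int_{x'}^x\nu_*+\sum_{I,J}\Big(2\operatorname{Re}\int_{x'}^x\nu_I\Big)(\ell^{-1})_{IJ}\Big(2\operatorname{Re}\oint_{B_J}\nu_*\Big).\tag{6}$$
Indeed, both sides are single-valued and harmonic in $x$, have the same logarithmic singularities, and vanish at $x=x'$.

*Admissibility.* The residues and the $A$-periods locally trivialise the vector bundle $\pi_*\omega$ on $\bar X_N$, including at singular fibres. To check this, note that the $A$-periods determine a regular differential on $C_0$, hence on every $C_t$ when $\Delta$ is small. So $\nu_*$ and the $\nu_I$ extend locally to holomorphic sections of $\omega$.

Moving an $A$-cycle across a pole changes $\nu_*$ by a multiple of some $\nu_I$. Thus $V=\langle\nu_*,\nu_1,\dots,\nu_g\rangle$ is a unipotent local system of admissible forms. The integrals in (6), and those defining $\ell$, lie in $\operatorname{Per}(V)$ for every coordinate system. They are admissible by Lemma 3.1.

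*Rationality at $c_N$.* Work in the plumbing family over a neighbourhood of $c_N$, and again call all its parameters $t$. Let $\alpha$ be $\nu_*$ or one of the $\nu_I$. At each half-edge $j$, write its Laurent series as $\alpha=\sum_ka_{j,k}(t)\,u_j^k\,du_j/u_j$.

The $a_{j,0}$ are integers. They are prescribed on the legs and outside the spanning tree, and they sum to zero at each vertex. For $k>0$, we have $a_{j,-k}=0$ at a leg. On an edge $e=\{j,j'\}$, the gluing gives
$$a_{j,-k}=-t_e^k\,a_{j',k}.$$

Expand $\alpha$ on each sphere as a power series in $t$. By these relations, the principal parts of a coefficient are determined by coefficients of lower degree in $t$. A rational form is determined by its principal parts. By induction, all coefficients lie in $O\,dz$. The coefficient of $t^0$ is an integer combination of $d\log z$ and $d\log(1-z)$. All the others have no residues, so they lie in $dO$.

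Now follow a primitive of $\alpha$ along a path. Its constant term changes by an element of $\mathbb Q[[t]]+\pi i\mathbb Z$ across a sphere, and by an element of $\mathbb Z\log t_e+2\pi i\mathbb Z$ across a neck. Hence every factor $2\operatorname{Re}\int\alpha$ in (6), and every $\ell_{IJ}$, has an expansion (1) with rational coefficients. The forms $\nu_I(x_i)$ also have rational expansions, since $u(x_i)=s_1\cdots s_i$.

Each edge of $\Gamma$ contributes three factors $\ell^{-1}$: one from (6) and two from $\kappa$. So $(2\pi i)^N(\det\ell)^{3|\Gamma|}$ times the integrand satisfies the hypotheses of Theorem 2.1. The statement about $\ell$ is the same argument with $N=0$. ∎

## 7. Proof of Theorem B

We first express $D_\Gamma$ through elliptic multiple zeta values with complex coefficients. This part follows the route announced by Panzer [Pa] and suggested by Brown [Br3]. Theorem A then controls the coefficients.

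### 7.1. Elliptic polylogarithms

Define $g^{(k)}$ by
$$\frac{\theta_1'(0)\,\theta_1(z+a)}{\theta_1(z)\,\theta_1(a)}=\sum_{k\ge0}g^{(k)}(z)\,a^{k-1}.$$
Thus $g^{(0)}=1$ and $g^{(1)}=\partial_z\log\theta_1$. We use the following standard properties [BL, BDDPT].

* The function $g^{(k)}$ has parity $(-1)^k$. It has at most simple poles, at lattice points, with constant residues.
* Its lattice translates are constant linear combinations of the $g^{(j)}$.
* By Fay's identity, $g^{(k)}(z-\xi)\,g^{(l)}(z-\xi')$ is a constant linear combination of products $g^{(a)}(\xi-\xi')\,g^{(b)}(z-\xi)$ and $g^{(a)}(\xi-\xi')\,g^{(b)}(z-\xi')$.

An *$n$-word* is a word in the forms $g^{(k)}(z-z_j)\,dz$ with $0\le j\le n$. The punctures are the lattice translates of the $z_j$ in $\mathbb C$. Let $\mathcal E_n$ be the $\mathbb C$-algebra generated by $\log\eta$ and the iterated integrals of $n$-words along paths between punctures. These are regularised by moving each endpoint by $\epsilon$ and taking the constant term in $\epsilon$ and $\log\epsilon$. The algebra $\mathcal E_n$ is stable under analytic continuation on $X_n$.

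The next lemma is the elliptic version of the fibration basis in [BPP, §2.4].

**Lemma 7.1.** *Put $\xi=z_{n+1}$. Then $\mathcal E_{n+1}$ is spanned over $\mathcal E_n$ by the integrals $\int_0^\xi w$ of $n$-words $w$.*

*Proof.* The span is an algebra by the shuffle product. So it suffices to treat one iterated integral $I$ of an $(n+1)$-word. We use induction on its length $r$.

Let $\zeta_1,\dots,\zeta_r$ be the integration variables and $\zeta_0,\zeta_{r+1}$ the displaced endpoints. Put $\delta_i=1$ if the $i$-th letter or endpoint is attached to $\xi$, and $\delta_i=0$ otherwise. Integration by parts gives
$$\partial_\xi I=\sum_{i=0}^r(\delta_{i+1}-\delta_i)\,I_i ,$$
where $I_i$ is the integral of the same product of functions over the face $\zeta_i=\zeta_{i+1}$. Apply Fay's identity on the inner faces, and take constant terms in $\epsilon$. Then $\partial_\xi I$ becomes a constant linear combination of functions $g^{(k)}(\xi-z_j)$, $j\le n$, times shorter iterated integrals. By induction,
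$$I=c+\sum_wc_w\int_0^\xi w,$$
with $c_w\in\mathcal E_n$ and $c$ independent of $\xi$.

It remains to show that $c\in\mathcal E_n$. Let $\xi\to0$ through positive reals. Each $\int_0^\xi w$ is a complex polynomial in $\log\xi$, up to $o(1)$. So it suffices to show that $I$ is a polynomial in $\log\xi$ over $\mathcal E_n$, up to $o(1)$.

Put $\rho=\sqrt\xi$, and consider the discs $|z-\lambda|\le\rho$ around the lattice points $\lambda$. Deform the path into a fixed number of pieces, each inside one disc or outside all of them, joined at points $\lambda+\rho$. All iterated integrals over these pieces are $O(|\log\xi|^N)$ for some $N$.

On an outer piece, setting $\xi=0$ changes each letter by $O(\xi|z-\lambda|^{-2})\,dz$, where $\lambda$ is the nearest lattice point. This has total mass $O(\rho)$. So the integrals over this piece are polynomials in $\log\xi$ over $\mathcal E_n$, up to $O(\rho|\log\xi|^N)$.

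On an inner piece put $z=\lambda+\xi s$. Each letter is a constant combination of $ds/s$ and $ds/(s-1)$, plus a holomorphic form of mass $O(\rho)$. So the integrals over this piece are complex polynomials in $\log\xi$, with the same error. The path composition formula completes the proof. ∎

**Corollary 7.2.** $\mathbb L^{n+|\Gamma|}D_\Gamma\in\mathcal E_0\cdot\overline{\mathcal E_0}$.

*Proof.* The algebra $\mathcal E_n$ contains $\tau$ and the $z_i$. It contains $\log\theta_1(z_i-z_j)$, because $\theta_1'(0)=2\pi\eta^3$. So $\mathbb L^{n+|\Gamma|}$ times the integrand has its coefficient in $\mathcal E_n\cdot\overline{\mathcal E_n}$.

Let $f\in\mathcal E_{m+1}$. By Lemma 7.1, $f$ has only logarithmic singularities in $z_{m+1}$, and the regularised integrals of $f\,dz_{m+1}$ lie in $\mathcal E_m$. Use the coordinates $u_j=z_{m+1}-z_j$ and $k_0=0$. Then the coefficients $a_{0,l}$ vanish. Proposition 3.2 shows that integration maps single-valued integrable members of our class with coefficient in $\mathcal E_{m+1}\cdot\overline{\mathcal E_{m+1}}$ into $\mathcal E_m\cdot\overline{\mathcal E_m}$. Apply this $n$ times. ∎

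### 7.2. Three cited results

For even $k\ge0$, let $\varepsilon_k$ be the homogeneous derivation of the free Lie algebra on $\mathsf x,\mathsf y$ with $\varepsilon_k(\mathsf x)=\operatorname{ad}_{\mathsf x}^k\mathsf y$ and $\varepsilon_k[\mathsf x,\mathsf y]=0$. The derivation $\varepsilon_2$ commutes with all the others. Let $\mathcal U=\mathcal U^{\rm geom}$ be the pro-unipotent group over $\mathbb Q$ whose Lie algebra is generated by the $\operatorname{ad}_{\varepsilon_0}^j\varepsilon_k$ with $k\ge4$. It carries an action of $SL_2$.

Consider the KZB equation along the zero section,
$$2\pi i\,\partial_\tau Z=-\Big(\varepsilon_0+\sum_{k\ge2}(k-1)G_k(\tau)\,\varepsilon_k\Big)Z,\tag{7}$$
where the $G_k$ are the Eisenstein series. Its transport is the product of three factors: an exponential of a multiple of $\tau\varepsilon_0$, an exponential of a multiple of $\varepsilon_2\log\eta$, and a series with values in $\mathcal U$. After the generators are normalised as in [Br3], the last factor is Brown's series $J$ of iterated Eisenstein integrals.

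Let $\mathcal I\subset\mathbb Q[[q]][\log q]$ be the $\mathbb Q$-algebra generated by $\log q$, $\log\eta$ and the functions $\varphi(J)$ with $\varphi\in\mathcal O(\mathcal U)$.

**(E)** *Enriquez [En, §1].* The regularised holonomies $\mathsf A(\tau),\mathsf B(\tau)$ of $-\sum_kg^{(k)}(z)\operatorname{ad}_{\mathsf x}^k(\mathsf y)\,dz$ along $[0,1]$ and $[0,\tau]$, normalised by constant factors, satisfy (7).

The elements $\operatorname{ad}^k_{\mathsf x}\mathsf y$ are free generators. Paths between lattice points are composed of translates of these two segments and turns around punctures. Hence $\mathcal E_0\subset\mathbb C\,\mathcal I$.

**(M)** *Matthes [Ma, Theorem 3.1].* The iterated integrals of all words in $1,G_2,G_4,\dots$ are linearly independent over the ring $QM$ of quasimodular forms.

The ring $\mathbb Q[\log q,\log\eta]\otimes\mathcal O(\mathcal U)$ is the coordinate ring of a quotient of the free pro-unipotent group on these letters. Hence evaluation on $J$ is injective on $QM[\log q,\log\eta]\otimes\mathcal O(\mathcal U)$, where the two logarithms are treated as indeterminates. In particular $QM\cap\mathbb C\,\mathcal I=\mathbb C$.

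**(B)** *Brown [Br3, §8].* There is an $SL_2(\mathbb Z)$-equivariant series $J^{\rm eqv}=JK$ with $K=(b^{\rm sv})^{-1}\phi^{\rm sv}(\bar J)^{-1}$. Here $b^{\rm sv}$ is a point of $\mathcal U$ and $\phi^{\rm sv}$ is an automorphism, both defined over $R$. In particular $K\in\mathcal U(R\,\bar{\mathcal I})$.

Decompose $\mathcal O(\mathcal U)$ into irreducible representations of $SL_2$. Evaluating each on $J^{\rm eqv}$ gives a homogeneous polynomial
$$\sum_{r+s=2k}c_{r,s}\,(\mathsf X-\log q\;\mathsf Y)^r(\mathsf X+\log\bar q\;\mathsf Y)^s.$$
The *components* $c=c_{r,s}$ are modular of weights $(r,s)$. By definition, they span $\mathcal{MI}^E$ over $R$.

We also note that $\log\tau$ is transcendental over $\mathbb C\,\mathcal I$. Elements of $\mathbb C\,\mathcal I$ are polynomials in $\tau$ with periodic coefficients, so this follows by replacing $\tau$ with $\tau+k$ and letting $k\to\infty$.

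### 7.3. End of the proof

By Corollary 7.2 and (E), $\mathbb L^{n+|\Gamma|}D_\Gamma$ lies in $\mathbb C\,\mathcal I\,\bar{\mathcal I}$. By Theorem A and descent, it lies in $R\,\mathcal I\,\bar{\mathcal I}$.

Substitute $J=J^{\rm eqv}K^{-1}$ and $\log q=2\mathbb L-\log\bar q$. The change of basis from coefficients of $J^{\rm eqv}$ to components is invertible over $\mathbb Q[\log\bar q,\mathbb L^{\pm1}]$. We obtain a finite sum over components,
$$D_\Gamma=\sum_cf_c\,c,\qquad f_c\in R\,\bar{\mathcal I}\,[\log\eta,\mathbb L^{\pm1}].\tag{8}$$

Let $\mathcal S$ be the ring generated by all antiholomorphic functions and by $\tau^{\pm1}$, $\log\tau$, $\log\eta$ and $\mathbb L^{-1}$. By (M), the transcendence of $\log\tau$, and polarisation, evaluation on $J$ is injective on $\mathcal S\otimes\mathcal O(\mathcal U)$. Translation by $K$ is an automorphism of this module. So the components $c$ are linearly independent over $\mathcal S$.

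Apply $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\tau$ to (8). The transformed coefficients still lie in $\mathcal S$, and $D_\Gamma$ is invariant. Therefore $f_c$ is modular of weights $(-r,-s)$ when $c$ has weights $(r,s)$.

Under $\tau\mapsto-1/\tau$, the function $\log\eta$ gains $\frac12\log(\tau/i)$. The functions $\tau,\log\tau,\log\eta$ are algebraically independent over the antiholomorphic functions. So the modularity of $f_c$ forces it to have degree zero in $\log\eta$.

Since $\mathbb L$ has weights $(-1,-1)$, the function
$$h=\overline{\mathbb L^{-r}f_c}=\sum_kh_k(\tau)\,\mathbb L^k,\qquad h_k\in\mathbb C\,\mathcal I,$$
is modular of weights $(r-s,0)$. In the identity $h(-1/\tau)=\tau^{r-s}h(\tau)$, treat $\bar\tau$ as an independent variable and let it tend to infinity. The left side stays bounded, so $h_k=0$ for $k>0$. The $h_k$ are periodic, so they lie in $\mathbb C[[q]]$.

Thus $h$ is an almost holomorphic modular form. By [KZ], $h_0$ is quasimodular of weight $r-s$ and determines $h$. By (M), $h_0$ is constant. Hence $h$ is constant, and it vanishes unless $r=s$.

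We conclude that $f_c=a_c\mathbb L^r$ for constants $a_c$ that vanish unless $r=s$. These constants lie in $R$, because the series coefficients of $f_c$ do by (8). So $D_\Gamma\in\sum_r\mathbb L^r\mathcal{MI}^E_{r,r}$. ∎
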